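# Every NP search problem is equivalent to approximating a bounded-degree CSP

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under the Unique Games Conjecture, one semidefinite program gives the optimal approximation ratio for every constraint satisfaction problem (CSP). Buhai et al. recently suggested an analogue for bounded degree: SDP rounding followed by local search may be optimal for every CSP. We give a negative answer. Every NP search problem is polynomial-time equivalent to attaining a certain approximation ratio, on all instances of degree at most three, for some binary CSP. Consequently, polynomial-time algorithms can beat the sum-of-squares integrality ratio. Under standard assumptions, approximation can also be NP-intermediate, quantum algorithms can have better worst-case ratios than all classical ones, and the optimal ratio is uncomputable. The failure of SDPs persists for a fixed CSP as the degree grows.

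## 1. Introduction

A *CSP* is a finite alphabet with a finite set of rational payoff functions taking values in $[0,1]$. An *instance* is a list of constraints of total weight 1, each applying a payoff function to distinct variables. Its *degree* is the largest number of constraints containing one variable. The *integrality ratio* of a relaxation is the infimum of the optimum divided by the relaxed optimum.

### Previous work

Raghavendra [25] showed that, in unbounded degree, the best polynomial-time ratio is the integrality ratio of a basic SDP. This assumes the Unique Games Conjecture, a proof of which has been announced [22]. The ratio is computable to any precision [26]. Thus quantum algorithms cannot improve it unless $\mathrm{NP}\subseteq\mathrm{BQP}$.

In degree $d$ one can often do better [15, 3, 11, 17], but by at most $O(1/\sqrt d)$ [29]. For Max-Cut, Buhai et al. [8] proved that the optimal gain lies between $\Omega(1/(d\log d))$ and $O(\log^2 d/d)$. Ghoshal et al. [12] and Ghosh [13] obtained gains for other Boolean 2-CSPs, including $\Omega(1/d)$ for Max-2SAT. Buhai et al. suggest that SDP rounding with vertex-level local search may be optimal for bounded-degree instances of all CSPs, giving a "Raghavendra-like characterization".

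Special families of instances are known that are easy but fool sum-of-squares (SoS) [9, 16], or that exhibit quantum advantage [24, 28]. These give no separation of worst-case ratios, because an approximation algorithm must handle every instance.

### Results

An oracle for an NP search problem $\mathcal R$ returns a witness whenever one exists.

**Theorem 1.** For every NP search problem $\mathcal R$ and every $d\ge3$, there are a binary CSP and constants $\alpha\in(0,1)$ and $\varepsilon>0$ with the following properties.

- **(a)** A deterministic polynomial-time algorithm with an oracle for $\mathcal R$ has ratio $\alpha+\varepsilon$ on all instances of degree at most $d$.
- **(b)** From an input $w$ one can compute in polynomial time an unweighted instance $I_w$ of degree at most $d$. If $w$ has a witness, then $I_w$ has optimum 1. Any assignment of value greater than $\alpha$ yields a witness in polynomial time.
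- **(c)** There are arbitrarily large $N$-variable instances of degree at most $d$ with optimum at most $\alpha$, on which SoS of degree $N^{\Omega(1)}$ has value 1.

The next two theorems fix the CSP and let the degree grow. Their algorithms are randomized.

**Theorem 2.** For every $\mathcal R$ there are a 4-ary CSP and constants $\alpha$ and $0<\kappa<\kappa'$ such that, for all large $d$, part (a) holds with ratio $\alpha+\kappa'/d$, and parts (b) and (c) hold with $\alpha+\kappa/d$ in place of $\alpha$.

**Theorem 3.** There are a 7-ary CSP and a constant $\alpha$ such that, for infinitely many $d$, the following holds in degree $d$. A polynomial-time algorithm has ratio $\alpha+\gamma_d$ with $\gamma_d>0$. The basic SDP strengthened by any constant number of Sherali–Adams levels has integrality ratio at most $\alpha+2^{-\Omega(d)}\gamma_d$.

All three theorems are unconditional. In each, a constant assignment has value $\alpha$ on every instance, so $\alpha$ is the SDP ratio in unbounded degree. Theorem 3 therefore shows that these SDPs do not determine the optimal gain even up to polynomial factors in $d$.

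**Corollary 4.** The following hold for binary CSPs on instances of degree at most 3.

1. Some CSP has a polynomial-time algorithm whose ratio exceeds the integrality ratio of SoS of degree $N^{\Omega(1)}$.
2. Assume the randomized Exponential Time Hypothesis. For every $c$, some CSP has a ratio attainable in polynomial time but not in time $O(N^c)$. So no scheme with a fixed running-time exponent, such as a fixed-level SDP followed by bounded-radius local search, is optimal for all CSPs.
3. If $\mathrm P\ne\mathrm{NP}$, some CSP has a ratio that is neither attainable in polynomial time nor NP-hard to attain.
4. If factoring has no classical randomized polynomial-time algorithm, some CSP has a quantum polynomial-time algorithm whose worst-case ratio exceeds every classical polynomial-time ratio by a constant.
5. If $\mathrm P\ne\mathrm{NP}$, no algorithm computes the optimal polynomial-time ratio of a given CSP to a given precision.

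Section 8 also gives a version for $\{0,1\}$-valued predicates. Our CSPs are artificial and have large alphabets. We leave open whether SDPs in degree $d$ always match the best algorithm in degree $O(d)$.

### The idea

We design a CSP that rewards either a solution or evidence that the instance is malformed. Well-formed instances encode inputs of $\mathcal R$ and admit no such evidence. On an arbitrary instance, the algorithm either finds evidence or splits the instance into nearly well-formed pieces, which it decodes and sends to the oracle.

The difficulty is to force global structure with a constant alphabet while tolerating a constant fraction of errors. We first use property (T) to recover an exact finite group, building on Kun [18] and Kun–Thom [19]. Inside the group we recover a vector space, then general computation, and finally a probabilistically checkable encoding of the input.

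## 2. The main proposition

**Errors.** Each argument has a small error parameter $\varepsilon$. We write $o(1)$ for a quantity that tends to zero with $\varepsilon$, *uniformly in the input size*. "Almost all" means all but an $o(1)$ fraction. A *near-bijection* is a map that becomes a bijection after removing an $o(1)$ fraction of each side. Algorithms use a fixed, sufficiently small $\varepsilon$, and their thresholds are constants depending on it.

**Formulas.** A *formula* consists of permutations $a_1,a_2,a_3$ of $\{0,1\}^n$ and predicates $\beta(u)\subseteq\{0,1\}^4$. An assignment $f:\{0,1\}^n\to\{0,1\}$ satisfies it at $u$ if
$$(f(u),f(a_1u),f(a_2u),f(a_3u))\in\beta(u).$$
Any bounded-occurrence Boolean 3-CSP can be put in this form with a constant-factor loss in its gap. Use one point per occurrence. Let $a_1,a_2$ rotate the occurrences in a clause, and let $a_3$ cycle through those of a variable. Pad with trivial points.

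The PCP theorem [2], in its standard witness-preserving form, gives $\delta>0$ and a polynomial-time map $w\mapsto\Phi_w$ to formulas with $2^n>|w|$. A witness yields a satisfying assignment, and an assignment violating less than a $\delta$ fraction yields a witness, both in polynomial time.

Hopkins and Lin [16] construct, in polynomial time, bounded-occurrence 3-XOR instances that are a constant fraction away from satisfiable but have SoS value 1 at linear degree. Decreasing $\delta$ if necessary, we add to $\mathcal R$ new inputs without witnesses whose formulas are these instances.

**Systems.** A *signature* is a finite set $S$ of generators and a finite set $B$ of labels. A *system* is a finite set $X$ with a permutation for each generator and a label at each point. Words in the generators and their inverses act on $X$. For a finite set $T$ of words and any function $f$ on $X$, put
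$$\partial_T f=\sum_{\omega\in T}\Pr_x[f(\omega x)\ne f(x)].$$

A *local objective* is defined on functions $f$ from $X$ to a fixed finite alphabet with a default symbol. It has the form $\Psi(f)=\mathbb E_x\psi(x)$, where $\psi(x)$ is a fixed rational-valued function of the symbols and labels at finitely many points $\omega x$. We require $\psi\le1$, and $\psi(x)=0$ when all those symbols are the default.

A *rule* $[T\vdash\omega]$, optionally restricted to labels in $B'\subseteq B$, is the local objective
$$\Pr_x[\text{$x$ has a label in $B'$ and } f(\omega x)\ne f(x)]-K\,\partial_Tf$$
on functions $f:X\to\{0,1\}$. Here $K$ is a large constant. A positive value is evidence that $\omega$ does not preserve the orbits of $T$.

**Proposition 5.** There are a signature, finitely many rules, a local objective $M$, and $\varepsilon_1>0$ such that:

1. From $w$ one can compute in polynomial time a system $X_w$ and a map $u:X_w\to\{0,1\}^n$. The systems $X_w$ are expanders, and every rule is nonpositive on them. If $f$ satisfies $\Phi_w$ at $u(x)$, then the term of $M(f\circ u)$ at $x$ is 1. Any function with $M>0$ on $X_w$ yields a witness in polynomial time.
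2. Given any system with $\max M\ge1-\varepsilon_1$, a polynomial-time algorithm with an oracle for $\mathcal R$ finds a function of value at least $\varepsilon_1$ for $M$ or for some rule.

We first deduce Theorem 1, and then prove the proposition in Sections 4–6.

## 3. Proof of Theorem 1

### The CSP

Fix a connected simple $d$-regular graph $\mathcal T$, an orientation, and a spanning tree with at least $|S|$ non-tree edges. Adding unused generators, identify the non-tree edges with $S$.

A system $X$ defines a cover of $\mathcal T$ with vertex set $V(\mathcal T)\times X$. A tree edge $ab$ lifts to the edges $(a,x)(b,x)$, and a non-tree edge $s=ab$ lifts to the edges $(a,x)(b,sx)$. The *type* of an edge is its image in $\mathcal T$. For one distinguished tree edge, the type also includes the label of $x$. Every typed cover of $\mathcal T$ comes from a system in this way.

Our CSP has one payoff function for each type. Call the vertices of $\mathcal T$ *sorts*, and the $d$ edges at a sort its *ports*. A variable holds a separate state for each sort, and a constraint reads only the states for the sorts of its endpoints. By splitting variables, we may therefore assume that each has a single sort. This does not increase the degree.

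We implement a local objective $\Psi$ as follows. A variable is either *null* or holds a *view*. A view specifies symbols and edge labels on a ball of large constant radius in the universal cover of $\mathcal T$, with the symbol of $x$ kept at $(a_0,x)$ for a fixed sort $a_0$. On an edge with tail $(a,x)$, define $\hat\psi$ to be:

- $0$, if both endpoints are null;
- $\psi(x)$ as computed from the tail's view, if both endpoints hold views that agree on their overlap and with the type of the edge;
- $-K'$, otherwise.

On a cover, let $f(x)$ be the central symbol of the view at $(a_0,x)$, or the default if that variable is null. If no penalized edge lies within a sufficiently large constant distance of an edge, then the nearby variables are either all null or all truthful. In both cases $\hat\psi=\psi(x)$ on that edge. Each penalized edge is near only $O(1)$ edges. Hence, for large $K'$,
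$$\mathbb E\,\hat\psi\le\Psi(f).\tag{1}$$
Truthful views of any $f$ give equality.

A state has one such component for $M$ and one for each rule. It also has a *pointer*, which is null or a port. At an endpoint of a constraint, the pointer contributes $0$ if it is null, and otherwise
$$b=\mathbf 1[\text{it points to this constraint's port}]-1/d.$$
Define
$$m=\hat\psi_M,\qquad c=\tfrac12\sum_{\text{rules}}\hat\psi+\tfrac14\sum_{\text{endpoints}}b,\qquad g=\min\Big\{m+c,\ \frac{1+m}2\Big\}.$$
Then $g\le1$. The payoff is $\alpha+(1-\alpha)g$, with a rational $\alpha<1$ large enough to make it nonnegative. We call the weighted average of $g$ the *gain*. The all-null assignment has gain 0. If only one component is non-null, then $g=m+c$.

### Parts (b) and (c)

Let $I_w$ be the cover defined by $X_w$. The pointer terms average to zero. By (1), the gain is at most $M(f)$ for the decoded $f$, so positive gain yields a witness. A satisfying assignment of $\Phi_w$ gives gain 1 through truthful views. This proves (b).

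In that assignment, each state depends on $O(1)$ variables of $\Phi_w$, and each payoff is 1 whenever one corresponding constraint of $\Phi_w$ holds. Substituting the Hopkins–Lin pseudo-distribution proves (c).

### Part (a)

It suffices to prove the following statement.

> **(A)** If some assignment has gain at least $1-\varepsilon$, the oracle algorithm finds one of gain at least $\varepsilon$.

Indeed, on all other instances the null assignment already beats ratio $\alpha$ by a constant.

Let $\mu_v^+$ and $\mu_v^-$ be the largest and smallest total weights at a port of $v$. Pointing every variable to its heaviest port gains at least $\frac1{4d}\sum_v(\mu_v^+-\mu_v^-)$. So we may assume this sum is $O(\varepsilon)$.

Delete the variables with $\mu_v^-<(1-\sqrt\varepsilon)\mu_v^+$, losing weight $O(\sqrt\varepsilon)$. Every other non-isolated variable uses all $d$ ports. *By the degree bound, it has exactly one constraint at each port.*

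Classify a constraint of weight $\mu$ by $\lfloor\theta+\varepsilon^{-1/4}\ln\mu\rfloor$. For uniform $\theta\in[0,1]$, a remaining variable meets two classes with probability $O(\varepsilon^{1/4})$. Choose a good $\theta$ and delete those variables too. Within each class, the weights agree up to a factor $1+o(1)$.

Within a class, the numbers of variables of different sorts differ by at most the number of empty ports. We can therefore complete each class to a cover of $\mathcal T$ by adding dummy variables and edges, of total weight $o(1)$ over all classes. Thus, after changing $o(1)$ weight, the instance is a disjoint union of uniformly weighted covers.

Gain $1-\varepsilon$ implies $\mathbb E m\ge1-2\varepsilon$. By (1), almost all the weight lies in covers whose systems have $\max M\ge1-\varepsilon_1$. Run Proposition 5 on every cover, using the null assignment where it fails. The total gain is at least $\varepsilon_1/2-o(1)$, which proves (A). ∎

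## 4. A checker whose queries are permutations

A *layout* of dimension $\ell$ consists of permutations $q_1,\dots,q_k$ of $\{0,1\}^\ell$, predicates $\beta(z)\subseteq\{0,1\}^4$, and a table $D(z)\in\{0,1\}^{\ell^c}$. Write $z=(u,z')$ with $u\in\{0,1\}^n$. The layout *agrees with $\Phi_w$ at $z$* if $\beta(z)$ is the predicate of $\Phi_w$ at $u$ and $q_iz=(a_iu,z')$ for $i\le3$.

**Lemma 6.** There are constants $k,c$ and a polynomial-time predicate
$$V\big(z,\beta(z),D(z),(q_iz,D(q_iz))_{i\le k}\big)$$
with the following properties.

1. From $w$ one can compute in polynomial time a layout, with $\ell=O(n)$ divisible by 3, that satisfies $V$ and agrees with $\Phi_w$ everywhere.
2. From a layout satisfying $V$ almost everywhere, one can compute in time $2^{O(\ell)}$ an input $w$ such that the layout agrees with $\Phi_w$ on at least a $1-\delta/4$ fraction of points.

*Proof.* We use two standard results.

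- **PCPs of proximity [6].** For each language in P and each $\delta'>0$, there is a nonadaptive verifier that uses $O(\log N)$ coins and $\operatorname{polylog}N$ time, with oracle access to an input of length $N$ and a proof. Members have polynomial-time computable proofs that are always accepted. Inputs $\delta'$-far from the language are accepted with probability at most $1/2$.
- **The low-degree test [2].** Let $|\mathbb F|$ exceed a suitable polynomial in a degree bound. If a function on $\mathbb F^m$ is $o(1)$-close to that degree on an average line, then it is $o(1)$-close to a polynomial of that total degree. The polynomial can be recovered in time $|\mathbb F|^{O(m)}$.

Fix efficiently decodable binary codes of constant relative distance. Let $y_w$ have two halves of equal length. The first encodes $w$, padded to a length determined by $n$. The second has $2^n$ blocks, where block $u$ encodes $(\beta(u),a_1u,a_2u,a_3u)$. The language of all strings $y_w$ is in P. Fix a proximity verifier for it, with $\delta'$ much smaller than $\delta$.

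Store $y_w$ and its proof as the values on a grid of a polynomial $P:\mathbb F^m\to\mathbb F$ of degree $\operatorname{poly}(n)$. Take $m=O(n/\log n)$, and let $\mathbb F$ have characteristic 2 and sufficiently large size $\operatorname{poly}(n)$.

Let $\ell=Cn$, where $C$ is a large multiple of 3. The predicate $V$ rejects all other dimensions. Parse $z$ as $(u,\rho,a,b,\theta)$ followed by padding. Here $\rho$ is the verifier's randomness, $a,b\in\mathbb F^m$, and $\theta\in\mathbb F$.

The verifier's queries and block $u$ give $Q=\operatorname{poly}(n)$ addresses. Following [2], let $\gamma$ be the curve of degree at most $Q$ that visits these addresses at $Q$ fixed *special* parameters and visits $a$ at one further fixed parameter. The honest $D(z)$ consists of $P(a)$, the univariate polynomial $s\mapsto P(a+sb)$, and the univariate polynomial $P\circ\gamma$.

The predicate $V$ makes the following checks.

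1. The first entry is unchanged along the edges of an explicit bounded-degree expander on all the bits other than $a$. The other entries are unchanged along such an expander on $\theta$.
2. The line polynomial at $\theta$ equals the first entry at the point obtained by replacing $a$ with $a+\theta b$.
3. If $\theta$ is not special, the curve polynomial at $\theta$ equals the first entry at the point obtained by replacing $a$ with $\gamma(\theta)$.
4. The values of the curve polynomial at the special parameters are bits. They make the verifier accept, and they show that block $u$ encodes $\beta(z)$ and the first $n$ bits of $q_1z,q_2z,q_3z$. These three permutations leave $z'$ unchanged.

Each comparison in checks 1–3 is along a permutation of $\{0,1\}^\ell$. In check 3 this holds because $\gamma(\theta)$ is an invertible affine function of $a$; use the identity when $\theta$ is special. These permutations are $q_4,\dots,q_k$, and $V$ also checks their values by recomputing them. Part 1 follows.

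Suppose $V$ holds almost everywhere. By check 1, the first entry is almost a function of $a$, and the others are almost independent of $\theta$. By check 2, that function is close to a low-degree polynomial $P$, which we recover. A curve polynomial different from $P\circ\gamma$ disagrees with it at most non-special parameters. So check 3 shows that almost every curve polynomial is $P\circ\gamma$.

Check 4 therefore holds, for almost all $(u,\rho)$, for the string stored in $P$. Its input part is $\delta'$-close to some $y_w$, and we decode $w$ from the first half. Only an $O(\delta')$ fraction of the blocks can be incorrect codewords. This proves part 2. ∎

## 5. Recovering exact algebraic structure

Fix a finitely presented group $\Gamma$ with property (T). Its connected finite Schreier graphs expand uniformly [4].

A family $L$ of permutations of $X$, indexed by the generators of $\Gamma$, is an *almost action* if each defining relator fixes almost all points. Let $e(A)$ count the edges $\{x,sx\}$, $s\in L$, that leave $A$. We say that $X$ *expands under $L$* if, for all $A\subseteq X$,
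$$\min(|A|,|X\setminus A|)\le O(e(A))+o(|X|).$$
In that case, every function $f$ with $\partial_Lf=o(1)$ is almost constant.

A point is *$h$-good* if it is fixed by every word of length at most $h$ that is trivial in $\Gamma$. In an almost action, almost all points are $h$-good, provided $h\to\infty$ slowly enough.

### Expander decomposition

The next lemma and the existence part of Lemma 8 follow Kun [18]. We include proofs because we need algorithms and allow non-free actions.

**Lemma 7.** There is a constant $C$ such that, for every $\eta>0$, the following holds for large $h$. Given a set $A$ of $h$-good points, one can compute in polynomial time a set $A'$ with $|A'\triangle A|\le Ce(A)$ and $e(A')\le\eta|A|$.

*Proof.* Let $\Delta=\frac1{4|L|}\sum_{s\in L}(1-s)^*(1-s)$, so that $0\preceq\Delta\preceq1$. By Ozawa's theorem [23], for some $\kappa>0$ the element $\Delta^2-\kappa\Delta$ is a finite sum of hermitian squares in $\mathbb R[\Gamma]$. This identity uses finitely many relations. It therefore holds when applied to any $f$ supported on sufficiently good points.

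For such $f$, the energy $\mathcal E(f)=\langle f,\Delta f\rangle$ satisfies
$$\mathcal E((1-\Delta)f)\le\langle f,(\Delta-\Delta^2)f\rangle\le(1-\kappa)\mathcal E(f),\qquad \|\Delta f\|^2\le\mathcal E(f).$$
Neighbors of $h$-good points are $(h-2)$-good. So, if $h$ is large in terms of $j$, the function $f_j=(1-\Delta)^j1_A$ satisfies
$$\mathcal E(f_j)\le(1-\kappa)^j|A|,\qquad\|f_j-1_A\|^2=O(e(A)).$$
The second bound comes from summing a geometric series and is independent of $j$.

Every level set $\{f_j>\theta\}$ with $\theta\in[1/3,2/3]$ is therefore within $O(e(A))$ of $A$. Only $O(|A|)$ edges touch $\{f_j\ge1/3\}$. By Cauchy–Schwarz, the average boundary of these level sets is $O((1-\kappa)^{j/2}|A|)$. Take $j$ large and choose the best level set. ∎

**Lemma 8.** Given an almost action, one can compute in polynomial time a partition of $X$ with $o(|X|)$ crossing edges, such that almost all points lie in parts that expand.

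*Proof.* **Existence.** Let $h\to\infty$ slowly, and put $\phi=1/(4C)$. While possible, choose a smallest nonempty set $A$ of unused $h$-good points with $e(A)\le\phi|A|$. Apply Lemma 7, and make the unused $h$-good points of $A'$ into a new *block* $P$. Then $\frac34|A|\le|P|\le\frac54|A|$. By minimality,
$$e(U)\ge\phi|U|\quad\text{whenever }U\subseteq P\text{ and }|U|\le|P|/2.\tag{2}$$

An edge from $P$ to a later block, or to a leftover good point, leaves $A'$. Hence $\sum_Pe(P)=o(|X|)$. The set $Z$ of leftover good points satisfies $\phi|Z|\le e(Z)=o(|X|)$. Discarding the blocks with $e(P)>\phi|P|/16$ loses another $o(|X|)$ points.

**Cores.** Put $\lambda=\phi/2$. Call $A$ *stable* if $e(A\triangle U)\ge e(A)-\lambda|U|$ for all $U$. Complements of stable sets are stable. We claim that every block $P$ has a *core*, missing at most $4e(P)/\phi$ of its points, that no stable set splits.

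The function $F(U)=e(P\setminus U)-\lambda|U|$ is submodular on subsets of $P$. Let $A$ be stable and put $U=A\cap P$. For $U_0\subseteq U$, submodularity of $e$ and stability give
$$e((X\setminus P)\cup U)-e((X\setminus P)\cup U_0)\le e(A)-e(A\setminus(U\setminus U_0))\le\lambda|U\setminus U_0|.$$
Thus $F(U)\le F(U_0)$. Submodularity of $F$ now gives $F(Z\cup U)\le F(Z)$ for all $Z\subseteq P$.

Consequently, any union $Z$ of such sets $U$ has $F(Z)\le F(\varnothing)$, and hence $e(Z)\le2e(P)+\lambda|Z|$. If $|Z|\le|P|/2$, then (2) gives
$$|Z|\le4e(P)/\phi\le|P|/4.$$
Now add, one at a time, all the sets $A\cap P$ of size at most $|P|/2$, with $A$ stable. Each has size at most $|P|/4$, so the displayed bound persists by induction. The complement of their union in $P$ is the required core.

**The algorithm.** Maintain the common refinement of the stable sets found so far. It never splits a core. Suppose we find, inside a part $Q$, a set $A$ with
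$$\min(|A|,|Q\setminus A|)>e(A)/\lambda.\tag{3}$$
As in cut improvement [1], use a minimum cut to minimize $e(A^*)+\lambda|A^*\triangle A|$. The minimizer is stable. It differs from $A$ in at most $e(A)/\lambda$ points, so it splits $Q$. We refine by $A^*$, which can happen at most $|X|$ times.

Choose $\theta=o(1)$ tending to zero slowly, and put $\zeta=\theta^{1/4}$. To search for $A$, repeatedly remove the smaller side of a Cheeger sweep cut from what remains of $Q$, until at least $\zeta|Q|$ points have been removed. Stop refining when this procedure fails to give (3) in every part.

Since cores are never split, there are $o(|X|)$ crossing edges. Moreover, almost all points lie in parts $Q$ that have at most $\theta|Q|$ non-core points and at most $\theta|Q|$ incident edges not contained in a core.

Suppose no core occupies a $1-4\zeta$ fraction of such a part. Grouping its cores and other points gives a cut with at most $\theta|Q|$ edges and both sides of size at least $2\zeta|Q|$. Throughout the search, the remainder then has a cut of edge expansion at most $\theta/\zeta$. By Cheeger's inequality, the search returns a set with both sides of size at least $\zeta|Q|$ and $e(A)=O(\theta^{3/8})|Q|$. This satisfies (3), a contradiction.

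So $Q$ is almost a single core, and it expands by (2). ∎

### Groups of almost automorphisms

Use normalized Hamming distance on permutations, and write $\sigma\approx\tau$ for distance $o(1)$. For a family of permutations, define the *defect* $\operatorname{def}(\sigma)$ as the average of $\operatorname{dist}(\sigma s,s\sigma)$ over the family. Defect is subadditive and invariant under inversion.

We use an observation of Kun and Thom [19]. Suppose that, for some $\eta=o(1)$:

- **(G1)** any two permutations of defect at most $\eta$ are at distance $o(1)$ or $1-o(1)$;
- **(G2)** every permutation of defect at most $2\eta$ is within $o(1)$ of one of defect at most $\eta$.

Then closeness is an equivalence relation on the permutations of defect at most $\eta$. The classes form a finite group: compose representatives and apply (G2). Well-definedness and associativity follow from (G1) and the triangle inequality.

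**Lemma 9.** Let $L,L'$ be almost actions of $\Gamma$ on $X$. Suppose $X$ expands under each, and $ss'\approx s's$ for all $s\in L$ and $s'\in L'$. One can compute in polynomial time a finite quotient $G$ of $\Gamma$ and a near-bijection $G\to X$ under which $L$ almost everywhere acts by left multiplication.

*Proof.* Measure defect against $L'$. The agreement set of two permutations of small defect is almost $L'$-invariant. Expansion gives (G1).

For (G2), let $\operatorname{def}(\sigma)$ be below a small constant. Consider the graph $A\subseteq X^2$ of $\sigma$, with $L'$ acting diagonally. Remove the $o(|X|)$ pairs that are not $h$-good and apply Lemma 7. We obtain $A'$ with
$$e(A')=o(|X|),\qquad |A'\triangle A|\le(O(\operatorname{def}\sigma)+o(1))|X|\le|X|/4.$$

Let $A''$ consist of the elements of $A'$ that are alone in both their row and their column. It contains at least $|X|-2|A'\triangle A|$ elements of $A$. If a generator moves an element out of $A''$, then a boundary edge of $A'$ meets that element's row or column. Hence $e(A'')=O(e(A'))$.

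The rows met by $A''$ therefore form an almost invariant set of density at least $1/2$, and so of density $1-o(1)$. Extend $A''$ to a permutation. Its distance from $\sigma$ is $O(\operatorname{def}\sigma)+o(1)$, and its defect is $o(1)$ with a bound independent of $\sigma$. This proves (G2) algorithmically.

Let $G$ be the group generated by the classes of $L$. The relators of $\Gamma$ hold in $G$, so $G$ is a quotient of $\Gamma$. Choose representatives $\rho(g)$. Define $G'$ and $\rho'$ symmetrically. We need two facts.

*First, for almost all $x$, the law $\nu_x$ of $\rho(g)x$, with $g$ uniform, is $o(1)$-close to uniform.* Since $\rho(g)s\approx\rho(gs)$, we have $\mathbb E_x\|\nu_{sx}-\nu_x\|_1=o(1)$ for $s\in L$. Correlated sampling gives a random function $f$ with $f(x)\sim\nu_x$ and $\Pr[f(x)\ne f(y)]\le\|\nu_x-\nu_y\|_1$. By expansion, $f$ is almost constant with probability $1-o(1)$. So almost every $\nu_x$ is close to the average of these laws, which is uniform. The same holds for $\rho'$.

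*Second, $\rho(g)\rho'(g')x=\rho'(g')\rho(g)x$ for almost all $(g,g',x)$.* Fix $g'$ and put $F(g)=\rho(g)^{-1}\rho'(g')\rho(g)$. Then $F(sg)\approx F(g)$ for $s\in L$. The Cayley graph of $G$ expands, so $F(g)\approx F(h)$ for almost all $(g,h)$. Equivalently, $\rho(gh^{-1})$ almost commutes with $\rho'(g')$.

Fix a typical $x$. Call $g$ good if the second fact holds at $(g,g',x)$ for 90% of the elements $g'$. Almost all $g$ are good. Suppose $g,h$ are good and $\rho(g)x=\rho(h)x$. Then $\rho(g)$ and $\rho(h)$ agree at $\rho'(g')x$ for 80% of the elements $g'$. By the first fact they agree on more than half of $X$, so $g=h$.

Thus $g\mapsto\rho(g)x$ is injective on almost all of $G$, and by the first fact it is a near-bijection. For typical $x$, we also have $s\rho(g)x=\rho(sg)x$ for almost all $g$. Finally, $|G|\le2|X|$, so we can enumerate $G$ by breadth-first search and try every $x$. ∎

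**Lemma 10.** Suppose an operation $*$ on a finite set $W$ satisfies, for almost all arguments,
$$(a*b)*b=a,\qquad a*b=b*a,\qquad(a*b)*c=(a*c)*b.$$
One can compute in polynomial time a near-bijection from $W$ to an $\mathbb F_2$-vector space under which $*$ is almost everywhere addition.

*Proof.* Put $\sigma_b(a)=a*b$ where $(a*b)*b=a$, and $\sigma_b(a)=a$ elsewhere. Each $\sigma_b$ is an involution. Measure defect against this family. The pair $(a,\sigma_ba)$ almost always equals $(a,\sigma_ab)$, so it is nearly uniform on $W^2$. This gives (G1).

Choose $\eta=o(1)$ so that almost all $a$ are *good*, meaning that $\operatorname{def}(\sigma_a)\le\eta/2$ and that $\sigma_ab=\sigma_ba$ for 90% of the elements $b$. If $\operatorname{def}(\sigma)=o(1)$, then almost always
$$\sigma\sigma_ab=\sigma\sigma_ba=\sigma_b\sigma a=\sigma_{\sigma a}b.$$
Hence
$$\sigma\approx\sigma_{\sigma a}\sigma_a\quad\text{for almost all }a.\tag{4}$$
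Taking both $a$ and $\sigma a$ good proves (G2).

Let $G$ be the resulting group. Each element commutes with almost all the classes $[\sigma_a]$, so (4) shows that $G$ is abelian. Each element is a product of two involutions, so $G$ has exponent 2. The same representation lets us list $G$.

The map $a\mapsto[\sigma_a]$ is injective on good elements, since equal classes imply $\sigma_ba=\sigma_ba'$ for some $b$. Let $Z$ be its image. By (4), $|(g+Z)\cap Z|\ge(1-o(1))|Z|$ for every $g$. Summing over $g$ gives $|Z|\ge(1-o(1))|G|$. Finally, (4) with $\sigma=\sigma_b$ identifies $*$ with addition. ∎

## 6. Proof of Proposition 5

Let $t$ be a large constant, and put
$$\Gamma=(\mathrm{SL}_3(\mathbb Z)\ltimes\mathbb Z^3)^t,\qquad H=\mathrm{SL}_3(\mathbb Z)^t.$$
For $J\subseteq[t]$, let $H_J$ be generated by $H$ and the translations in the factors outside $J$. These groups are finitely presented and have property (T) [4]. The signature contains two copies $L,L'$ of the generators of $\Gamma$. Let $T_J$ be a finite set of words in $L$ generating $H_J$.

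**The model $X_w$.** Take the layout from Lemma 6(1). Let $X_w$ be $\Gamma$ reduced modulo $2^{\ell/3}$, which has polynomial size. The generators $L$ act by left multiplication, and $L'$ act by right multiplication by inverses.

Write each point uniquely as $hv$, where $h$ is in the image of $H$ and $v=(v_1,\dots,v_t)$ is a translation. Identify $(\mathbb Z/2^{\ell/3})^3$, as a set, with $W=\mathbb F_2^\ell$. Call $r_i=v_i\in W$ the $i$th *register*. The orbits of $T_J$ are exactly the fibers of $r_J=(r_i)_{i\in J}$. Every further generator will permute the register values $W^t$ and leave $h$ fixed.

Every rule $[T\vdash\omega]$ below has $T\in\{\varnothing,L,L',T_J\}$, and in the model $\omega x$ lies in the $T$-orbit of $x$ wherever the rule applies. These orbits expand uniformly, so any $f$ is $O(\partial_Tf)$-close to a function constant on orbits. Hence every rule is nonpositive on $X_w$ once $K$ is large.

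**How the algorithm uses a rule.** Suppose it has computed a function $F$, with any range, such that $\partial_TF=o(1)$. Hash the values of $F$ to bits pairwise independently. The expected value of the rule is
$$\tfrac12\big(\Pr[\text{the rule applies at $x$ and }F(\omega x)\ne F(x)]-K\partial_TF\big).$$
By trying all the hash functions, the algorithm either finds value at least $\varepsilon$ and stops, or concludes that $F(\omega x)=F(x)$ for all but an $o(1)$ fraction of points, wherever the rule applies. We always assume the second outcome.

In Steps 1–5, assume that $X$ expands under both $L$ and $L'$, and that $\max M\ge1-o(1)$. Step 6 removes the expansion assumption.

### Step 1: registers

Include $[\varnothing\vdash\omega]$ for the relators of both copies of $\Gamma$ and for all commutators between $L$ and $L'$. Taking $F(x)=x$ verifies the hypotheses of Lemma 9. So we identify almost all of $X$ with a finite group $G=\Gamma/N$.

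The subgroup $HN$ equals $H\ltimes Z$ for an $H$-invariant lattice $Z\le\mathbb Z^{3t}$. For an elementary matrix $E_{ab}$ in one factor, $E_{ab}-1$ moves coordinate $b$ to position $a$ and kills all other coordinates. It follows that $Z=\prod_i m_i\mathbb Z^3$ for some positive integers $m_i$.

Hence $r_i(hvN)=v_i\bmod m_i$ is well defined. The tuple $(r_i)$ is uniform on a product $\prod_iW_i$, and the fibers of $r_J$ are the $H_J$-orbits. We compute these orbits and transfer the registers to $X$. They satisfy:

- **(R1)** $(r_1,\dots,r_t)$ is $o(1)$-close to uniform.
- **(R2)** $\partial_{T_J}r_J=o(1)$.
- **(R3)** If $\partial_{T_J}f=o(1)$, then $f$ is almost a function of $r_J$.

These properties survive re-encoding a register by a near-bijection. They let us impose two kinds of condition, each of which then holds almost everywhere.

- The rule $[T_J\vdash\omega\omega'^{-1}]$ imposes $r_J(\omega x)=r_J(\omega'x)$.
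- The rules $[T_{\{j\}}\vdash\omega s\omega^{-1}]$, for $s\in T_J$, impose that $r_j(\omega x)$ is a function of $r_J(x)$. We can compute this function by plurality.

For each generator introduced below, we impose which registers it preserves and which registers its outputs depend on, as in the model.

### Step 2: a vector space

Add generators that swap $r_1$ with $r_i$, and impose that their squares preserve all registers. They give almost mutually inverse maps between $W_1$ and $W_i$. After re-encoding, all registers take values in one set $W$, and these generators swap them almost everywhere. By conjugation, any other generator can now be applied to any choice of distinct registers.

Add a generator that in the model performs $r_1\leftarrow r_1+r_2$. In $X$ it performs $r_1\leftarrow r_1*r_2$ for some operation $*$. Each identity in Lemma 10 says that two words have the same effect on $r_1$, so we impose all three. After another re-encoding, $W$ is an $\mathbb F_2$-vector space and the generator performs addition.

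### Step 3: operations and identities

For $i\le k$, add a generator $\hat q_i$ performing $r_1\leftarrow q_i(r_1)$. By (R1), the decoded map $q_i$ nearly preserves the uniform distribution. We alter an $o(1)$ fraction of its values to make it a permutation.

We next add finitely many *operation symbols* $F$, specified in Step 4. Each has some linear arguments and possibly one further argument, its *address*. In the model, $F$ takes values in $W$ and is multilinear for each address. Its generator adds the value of $F$ on certain registers to a separate target register.

Impose that this generator commutes with adding a spare register to the target. Then in $X$, too, it almost everywhere adds some function $F$ of its arguments. Impose additivity in each linear argument, which is again an equality between words.

By the Blum–Luby–Rubinfeld theorem [7], an almost additive map between $\mathbb F_2$-spaces is close to an efficiently computable linear map. Apply this one argument at a time, using that distinct multilinear maps of fixed arity differ on a constant fraction of inputs. After altering an $o(1)$ fraction of values, $F$ is exactly multilinear at every address.

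Write $z=r_1$, and write $y_1,y_2,\dots$ for other registers. *Terms* are built from $z$, the $q_i(z)$ and the $y_j$ using sums and operation symbols, with every address equal to $z$ or some $q_i(z)$.

For each term $\tau$, a fixed word adds $\tau$ to a spare register and restores all the others. Sums correspond to products of words, and conjugation by $\hat q_i$ replaces $z$ with $q_i(z)$. To substitute a term in a linear argument, use a fresh register $y$ and the identity
$$F(\dots,\tau,\dots)=F(\dots,y+\tau,\dots)+F(\dots,y,\dots),$$
as in Ben-Or and Cleve [5]. We choose $t$ large enough for all the terms used.

We can therefore impose any fixed identity $\tau=0$, either everywhere or only at given labels. For fixed $z$, a term is a bounded-degree polynomial map in the $y_j$. If it is nonzero, it is nonzero on a constant fraction of inputs. Consequently, **an identity imposed everywhere holds, for almost all $z$, for all values of the $y_j$.** In particular, such an identity holds exactly if it does not involve $z$.

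### Step 4: general computation

Suppose $\ell=\dim W\ge1$. Introduce, without addresses, a bilinear product $\circ$, linear maps $U,U',U''$, and a constant $\mathbf e$. Impose associativity and $y\circ y=y$. Then $W$ is a finite Boolean ring, so we identify it with $\mathbb F_2^\ell$ under coordinatewise product.

Impose that $U$ and $U'$ are multiplicative, and that
$$U''(y+Uy)=y,\qquad y=U'Uy+\mathbf e\circ y,\qquad\mathbf e\circ U'y=0.\tag{5}$$
Give each point a label bit $b$, and impose $\mathbf e\circ r_2=b\,\mathbf e$ according to that label. In the model, $\mathbf e$ is the first basis vector, $b$ is the first bit of $r_2$, the maps $U,U'$ are the two shifts with zero fill, and $U''=(1+U)^{-1}$.

These conditions force that interpretation. The label rule shows that $\mathbf e$ has weight at most one. Multiplicativity gives $(Uy)_i=y_{\sigma(i)}$ for a partial map $\sigma$, with value zero where $\sigma$ is undefined. By (5), $U$ has no nonzero fixed vector, so $\sigma$ has no cycle.

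If $j$ is outside the image of $\sigma$, then $U$ kills the $j$th basis vector, and (5) forces that vector to be $\mathbf e$. So $\sigma$ is a single path, which we number $1,\dots,\ell$. Now (5) shows that $U'$ shifts the first $\ell-1$ basis vectors forward. Multiplicativity and the last identity show that it kills the last one.

Represent a binary array $A$, indexed by $[\ell]^a$, by the multilinear map
$$A(y_1,\dots,y_a)=\Big(\sum_{i_1,\dots,i_a}A_{i_1\dots i_a}(y_1)_{i_1}\cdots(y_a)_{i_a}\Big)\mathbf e.$$
The identity $\mathbf e\circ A=A$ forces an operation symbol to have this form. Terms express sums and tensor products of arrays, permutations of indices, fixing an index to 1, and shifting an index with zero fill. The term $\mathbf e\circ y$ represents the array $\iota_i=\mathbf 1[i=1]$.

Each identity in the following table determines its auxiliary array uniquely. Additional indices can be carried along.

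| Identity | What it provides |
|---|---|
| $Y_i+Y_{i-1}=\iota_i$ | The all-ones array $Y$ |
| $E_{ij}+E_{i-1,j-1}=\iota_i\iota_j$ | Equality and, by shifting, successor |
| $Z_{ijk}+Z_{i+1,j+1,k-1}=A_{ij}\iota_k$ | The diagonal $Z_{11k}=A_{kk}$ |
| $O_i=A_i\vee O_{i+1}$ | The quantifier $O_1=\bigvee_iA_i$ |

Diagonals of tensor products give pointwise products. Together with sums and $Y$, they give all Boolean connectives, including the one in the last row. Also, the array of bits of a term $\tau$ is represented by $Y(\tau\circ y)$.

Thus every first-order property of arrays over $[\ell]$, with successor, can be expressed by finitely many identities with auxiliary arrays. By Fagin's theorem [10], every polynomial-time property is first-order after adding existentially quantified arrays. These arrays encode a computation, so they can be found in polynomial time.

Apply this to the predicate $V$ of Lemma 6. Use addressed symbols for $D(z)$, for the sixteen bits of $\beta(z)$, and for the auxiliary arrays. Impose the identities asserting $V$. Also include a predicate in each point's label, and impose that it equals $\beta(z)$, bit by bit.

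All these rules hold in the model. In $X$, they yield a layout satisfying $V$ almost everywhere.

### Step 5: the main objective

Let $f:X\to\{\bot,0,1\}$, with default $\bot$. Say that $x$ *fails* if $f(x)\ne\bot$ and the tuple $(f(x),f(\hat q_1x),f(\hat q_2x),f(\hat q_3x))$ is not in the predicate labeling $x$. Define
$$M(f)=\Pr[f\ne\bot]-\delta^{-1}\Pr[x\text{ fails}]-K\,\partial_{T_{\{1\}}}f-K\,\partial_L\mathbf 1_{f=\bot}.$$

In the model, let $u(x)$ be the first $n$ bits of $r_1(x)$. The claim about $M(f\circ u)$ in Proposition 5(1) is immediate.

For the converse, expansion lets us make any $f$ either identically $\bot$ or a Boolean function of $r_1$, by changing a fraction $O(\partial_{T_{\{1\}}}f+\partial_L\mathbf 1_{f=\bot})$ of its values. For large $K$, this does not decrease $M$. If $M>0$, the result violates less than a $\delta$ fraction of the layout's constraints. These form disjoint copies of $\Phi_w$, and one copy yields a witness. This proves part 1.

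In $X$, the assumption $\max M\ge1-o(1)$ and (R3) show that some Boolean function of $r_1$ has value $1-o(1)$. If $\ell=0$, we try both constants.

Otherwise, apply Lemma 6(2) to obtain $w$. By averaging over $z'$, some assignment violates at most a $\delta/4+o(1)<\delta$ fraction of $\Phi_w$. Hence $w$ has a witness. The oracle supplies one, giving a satisfying assignment of $\Phi_w$. Pulled back to $X$, it has $M\ge3/4-o(1)$.

So there is a constant $\varepsilon_2>0$ such that, on expanding systems with sufficiently small errors, we find value at least $\varepsilon_2$ for one of the objectives.

### Step 6: arbitrary systems

Add the rules $[L\vdash s]$ and $[L'\vdash s]$ for every generator $s$. They hold in the model by transitivity.

Given any system with $\max M\ge1-\varepsilon$, the relator rules let us apply Lemma 8 to both $L$ and $L'$. The new rules show that both partitions are almost invariant under every generator. So is their common refinement.

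By expansion, almost every point lies in a part of the refinement that fills almost all of an $L$-expanding part and almost all of an $L'$-expanding part. Reconnect the crossing edges so that each part becomes a system. Then almost all points lie in systems that expand under both families and have $\max M\ge1-o(1)$.

Run Steps 1–5 on each part. Choose the objective that succeeds on the most points, and use its default symbol on the other parts. Its value on $X$ is $\Omega(\varepsilon_2)-o(1)$. This proves part 2. ∎

## 7. One CSP for growing degree

### Proof of Theorem 2

The idea is to reward any instance that does not spend almost all its degree on cliques.

Let $\Lambda$ be the CSP of Section 3 for degree 3, and let $\eta>0$ be small. For large $j$, choose an odd map $Q$ from $\mathbb R^j$ to a finite rational subset of the unit ball such that
$$\mathbb E\|Q(\mathbf g)-\mathbf g\|^2\le(\eta/10)^2,\qquad\mathbf g\sim N(0,I/j).$$

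A new constraint is a pair of $\Lambda$-constraints on four distinct variables. As before, variables have separate states for different sorts. A state consists of a $\Lambda$-state, a second pointer, a bit, and a table of *cells*. Each cell holds zero or a vector in the range of $Q$. An endpoint of a $\Lambda$-constraint uses the cell indexed by that constraint's type and the other endpoint's bit.

Let $\bar g$ be the average of the two $\Lambda$-gains, and let $\bar b$ be the average of the four new pointer terms. Let $\xi$ be minus the average of two inner products: that of the vectors used by the two tails, and that of the vectors used by the two heads. The new gain is
$$\min\Big\{\bar g+\frac{\bar b+\xi}4,\ \frac{1+\bar g}2\Big\}.$$
Convert it to a payoff as in Section 3, with a new $\alpha$.

**Hard instances.** Take $\lfloor d/3\rfloor+1$ copies of $I_w$, and form a new constraint from every two copies of the same edge. The degree is at most $d$, and $\bar b$ averages to zero. Since the squared norm of a sum of vectors is nonnegative,
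$$\mathbb E\,\xi\le1/\lfloor d/3\rfloor.\tag{6}$$
So gain above $1/(4\lfloor d/3\rfloor)$ implies positive gain on some copy of $I_w$. Assignments and pseudo-distributions of value 1 carry over by copying.

**The algorithm.** We may assume that the optimal gain is at least $1-\eta$, since otherwise the null assignment suffices for large $d$. Choose the bits independently at random.

Sample a constraint by weight and one of its four positions. This determines a variable $v$, a port $p$, a $\Lambda$-constraint $e$, and a cell $a$. Below, $\mathsf H$ denotes entropy in this experiment. We try the following three assignments and keep the best.

*Case 1: the best choice of the new pointers gains at least $\eta$.* This suffices for large $d$.

*Case 2: $\mathbb E_{\rm bits}\mathsf H(a\mid v)\ge\ln3+\eta$.* The inner products define a loopless multigraph on the cells. Its degrees $d_a$ sum to at most $d$ over the cells of any variable. Jensen's inequality gives
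$$\mathbb E\ln d_a\le\ln d-\mathsf H(a\mid v).$$

Give each edge an independent $N(0,I/j)$ vector, with opposite signs at its two ends. Let $\mathbf g_a$ be the sum at cell $a$ divided by $\sqrt{d_a}$, and store $Q(\mathbf g_a)$. Adjacent cells have Gaussian correlation at most $-(d_ad_{a'})^{-1/2}$. The Hermite expansion of $Q$ has only odd degrees, and its linear part has norm at least $1-\eta/10$. Therefore
$$\mathbb E\,\xi\ge(1-\eta/10)^2\,\mathbb E(d_ad_{a'})^{-1/2}\ge(1-\eta/10)^2\,\frac{3e^\eta}d\ge\frac{3+\eta}d.\tag{7}$$
With null $\Lambda$-states and pointers, the expected gain is at least $(3+\eta)/(4d)$.

*Case 3: neither holds.* Here $o(1)$ refers to $\eta\to0$, uniformly in $d$. Since Case 1 fails, $\mathsf H(p\mid v)\ge\ln3-o(1)$. A cell determines its port, so $\mathbb E_{\rm bits}\mathsf H(a\mid v,p)=o(1)$.

Thus two independent samples conditioned on $(v,p)$ almost always use the same cell. Distinct $\Lambda$-constraints at $v$ use different cells with probability at least $1/2$ over the bits. So the two samples almost always have the same $e$.

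Keep a $\Lambda$-constraint only if it is the heaviest at its port at both endpoints, breaking ties arbitrarily. This loses $o(1)$ weight and leaves a $\Lambda$-instance of degree at most 3 with optimal gain $1-o(1)$. Statement (A) then gives a constant gain.

Comparing (6) and (7) proves the theorem, with $\kappa=(1-\alpha)(3+\eta/2)/4$ and $\kappa'=(1-\alpha)(3+\eta)/4$. ∎

### Proof of Theorem 3

For Horn-3SAT, let $h(\theta)$ be the infimum of one minus the basic SDP value, over instances in which every assignment violates weight at least $\theta$. We use three known facts, for small $\theta$ and any $\zeta>0$.

- **(H1)** $0<h(\theta)\le2^{-\Omega(1/\theta)}$ [30, 14].
- **(H2)** If some assignment violates weight at most $h(\theta)/2$, one can efficiently find an assignment violating at most $\theta+\zeta$ [26].
- **(H3)** For every constant number of Sherali–Adams levels, there is an instance of strengthened SDP value at least $1-2h(\theta)$ in which every assignment violates at least $\theta-\zeta$ [27].

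Use the preceding construction with a problem $\mathcal R$ that has no witnesses, so no oracle is needed. Attach to each constraint a Horn clause, padded to three variables of a new sort. Let $\nu$ indicate that the clause is violated. Give each of the four old variables a switch, and define
$$\xi'=\begin{cases}0&\text{if all four switches are off},\\ \xi-\lambda\nu&\text{if all four are on},\\-K''&\text{otherwise.}\end{cases}$$
Here $\lambda$ is small and $K''$ is large, both independent of $d$. The gain is
$$\min\Big\{\bar g+\frac{\bar b+\xi'}4,\ \frac{1+\bar g}2-\frac\nu4\Big\},$$
converted to a payoff as before. Fix $3<\kappa_1<\kappa_2<\kappa_3<3+\eta$, and put $\theta_i=\kappa_i/(\lambda d)$.

**The algorithm.** If every assignment violates Horn weight greater than $h(\theta_3)/2$, then the optimum is $1-\Omega(h(\theta_3))$. The null assignment then has ratio $\alpha+\Omega(h(\theta_3))$.

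Otherwise, use (H2) with $\zeta=d^{-2}$ and run the preceding algorithm, turning the switches on only in Case 2. By (7) and $\kappa_3<3+\eta$, that case gains $\Omega(1/d)$. The other cases still beat ratio $\alpha$ by a constant. Hence we may take $\gamma_d=\Omega(h(\theta_3))$.

**The gap.** Start with an instance from Theorem 2(c) having $N$ constraints, where $N$ is very large. Take a Horn instance from (H3) with $\theta=\theta_2$ and $\zeta=d^{-2}$.

Sparsify it as in [29]. Replace a variable whose share of the occurrences is $p$ by $\lceil12pN/d\rceil$ copies, and sample $N$ clauses on random copies. There are $O(N/d)$ variables, each of expected degree at most $d/4$.

A fixed assignment violates less than a $(\theta_1+\theta_2)/2$ fraction with probability $\exp(-\Omega(N/(\lambda d)))$. For small $\lambda$, a union bound covers all assignments. Replace any clause containing a repeated variable, or a variable of degree above $d$, by a satisfiable clause on fresh variables. This affects an expected $e^{-\Omega(d)}$ fraction.

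We obtain a Horn instance of degree at most $d$ in which every assignment violates at least $\theta_1$. Its inherited relaxed value is at least $1-3h(\theta_2)$. Attach its $N$ clauses to the $N$ constraints.

The product of the two relaxed solutions, with switches off, has value $1-O(h(\theta_2))$. For a true assignment, $\bar g$ and $\bar b$ have nonpositive averages. The old variables form the product of an expander and a complete graph. So, for large $K''$, setting all switches to their majority value does not decrease $\mathbb E\xi'$. By (6),
$$\mathbb E\,\xi'\le\max\{0,\ 1/\lfloor d/3\rfloor-\kappa_1/d\}=0.$$
The optimum is therefore $\alpha$, and the integrality ratio is at most $\alpha+O(h(\theta_2))$.

Finally, $F(d)=-\log_2h(\kappa_2/(\lambda d))$ is finite, nondecreasing, and $\Omega(d)$ by (H1). If $F(d)-F(d\kappa_2/\kappa_3)$ were sublinear in $d$, iteration would make $F$ sublinear. Hence $h(\theta_2)\le2^{-\Omega(d)}h(\theta_3)$ for infinitely many $d$. ∎

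## 8. Consequences

*Proof of Corollary 4.* Apply Theorem 1 with $d=3$.

1. Take any polynomial-time solvable $\mathcal R$.
2. Let $\mathcal R_j$ be 3SAT on inputs of length $n$ with at most $j\log n$ variables. Each $\mathcal R_j$ is solvable in polynomial time. The maps $w\mapsto\Phi_w$ have a running-time exponent independent of $j$. This exponent bounds those of the proximity verifier and of $V$, hence the arities in Fagin's theorem and the number of registers. So $I_w$ has size $O_j(n^C)$ with $C$ independent of $j$. Attaining ratio $\alpha+\varepsilon$ in time $O(N^c)$ would solve $v$-variable 3SAT in time $2^{O(cv/j)}$. For large $j$ this contradicts the hypothesis.
3. Ladner's construction [20] gives a restriction of SAT to a polynomial-time decidable set of lengths that is neither in P nor NP-hard under Turing reductions. Its search problem reduces to its decision problem by fixing variables while preserving length. Take this search problem as $\mathcal R$.
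4. Take $\mathcal R$ to be factoring, and implement the oracle with Shor's algorithm [21].
5. The construction of the CSP and of $\alpha$ is effective from a clocked verifier for $\mathcal R$. In particular, the required expansion constants are computable from $t$ and fixed Kazhdan constants for $\mathrm{SL}_3(\mathbb Z)$ and $\mathrm{SL}_3(\mathbb Z)\ltimes\mathbb Z^3$. Given a Turing machine, let $\mathcal R$ be SAT restricted to lengths $n$ such that the machine halts within $n$ steps. If it halts, the optimal ratio is $\alpha$. If it does not, the optimal ratio exceeds $\alpha$. Computing optimal ratios to arbitrary precision would make non-halting recursively enumerable. ∎

**Predicates.** Theorem 1 and Corollary 4 also hold for $\{0,1\}$-valued payoffs, at a constant degree depending on $\mathcal R$.

Suppose all payoffs of the CSP in Section 3 are multiples of $1/q$. Give each variable a permutation of $[q]$ for each constraint type. Replace a payoff $P$ by the $q$ predicates "$\pi\pi'(j)\le qP$", for $j\in[q]$, where $\pi,\pi'$ are held by the two endpoints. These predicates average to $P$, so parts (b) and (c) hold in degree $qd$.

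For (a), group the constraints that come from one type on one pair of variables into a *bundle*. Call any weight above the minimum of a bundle's $q$ weights *excess*. If the total excess is small, discard it. What remains is an instance of the original CSP of degree at most $d$, and (A) applies.

Otherwise, bounded degree gives a matching of bundles with constant total excess. Use null states and random permutations, conditioned so that each matched bundle satisfies its $\alpha q$ heaviest predicates. Every other bundle sees independent uniform permutations. The expected value exceeds $\alpha$ by a constant, and conditional expectations derandomize the choice.
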